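\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{center}
{\LARGE Peak functions and solvability in top degree\\[2mm]
for systems of complex vector fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the complex associated with a smooth locally integrable structure, of arbitrary rank and corank, is locally exact in top degree if and only if its solutions obey the local maximum principle. On an abstract $CR$ manifold of arbitrary $CR$ codimension, the Poincar\'e lemma in top degree holds at a point if and only if no Levi form near that point is definite.
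\end{abstract}

\section{Introduction}

It has long been understood that if a system of complex vector fields has a solution which peaks, then the transposed equation is not solvable. Whether this is the only obstruction is a question going back to Cordaro and Hounie \cite{CH1} and, for real hypersurfaces in $\C^{n+1}$, to Cordaro and Treves \cite{CT}. We answer it affirmatively for all locally integrable structures and for all abstract $CR$ manifolds. Throughout, $M$ is a $\mathcal C^\infty$ oriented manifold of dimension $N$, and $W^s$ is the $L^2$ Sobolev space, with norm $\|\cdot\|_s$.

\medskip
A {\it locally integrable structure} of rank $n\geq1$ and corank $m=N-n\geq 1$ is a subbundle $\mathcal V\subset\C TM$ of rank $n$ whose annihilator is locally spanned by exact forms $dZ_1,\dots,dZ_m$. Near a point $p_0$ one can choose these functions, and coordinates $(x,t)\in\R^m\times\R^n$ centered at $p_0$, so that
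$$Z=x+i\Phi(x,t),\qquad \Phi \text{ real},\quad \Phi(0)=0,\quad \pa_x\Phi(0)=0$$
(see \cite[Chapter I]{BCH}). Let $L_1,\dots,L_n$ be the frame of $\mathcal V$ with $L_jt_l=\delta_{jl}$. In top degree, exactness of the differential complex of $\mathcal V$ amounts to the solvability of
\begin{equation}\label{top}
L_1u_1+\dots+L_nu_n=f .
\end{equation}
A {\it solution of $\mathcal V$} is a smooth function annihilated by $\mathcal V$. We say that the {\it maximum principle} holds in a coordinate neighborhood $U$ if
$$\max_{\ol\Omega}\re w=\max_{\pa \Omega}\re w$$
for every nonempty open $\Omega\Subset U$ and every solution $w$ of $\mathcal V$ defined near $\ol\Omega$.

\medskip
An {\it abstract $CR$ structure} of type $(n,k)$, where $N=2n+k$ and $n,k\ge1$, is an involutive subbundle $T^{0,1}M\subset\C TM$ of rank $n$ which meets its conjugate only in the zero section. It need not be locally integrable. Let $H^oM$ be the bundle of real covectors annihilating $T^{0,1}M$. For a section $L$ of $T^{0,1}M$ let $T_L=-i[L,\ol L]$, a real vector field. The {\it Levi form} at $\xi\in H^o_xM$ is the Hermitian form $L(x)\mapsto\xi(T_L)$. We call $x$ a {\it definite point} if this form is definite for some $\xi\in H^o_xM$. For the complex $\opa_M$ and its smooth cohomology groups $H^{p,j}(M)$, $0\le p\le n+k$, $0\le j\le n$, we follow \cite{HN1}.

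\medskip
We prove three theorems.

\begin{thm}\label{A}
For a smooth locally integrable structure and a point $p_0\in M$, the following are equivalent.
\begin{itemize}
\item[(a)] For every smooth germ $f$ at $p_0$, equation (\ref{top}) has a distribution solution near $p_0$.
\item[(b)] The maximum principle holds in some neighborhood of $p_0$.
\item[(c)] There is a neighborhood $V$ of $p_0$ such that, for $f$ defined near $\ol V$, equation (\ref{top}) has a smooth solution on $V$ if $f$ is smooth, and a solution of class $W^{s-2N-3}$ on $V$ if $f$ is of class $W^s$, $s\in\Z$.
\end{itemize}
\end{thm}

\begin{thm}\label{B}
Let $M$ be an abstract $CR$ manifold of type $(n,k)$, let $p_0\in M$ and $0\leq p\leq n+k$. For the equation $\opa_Mu=f$ with $f$ of bidegree $(p,n)$, each of the statements (a) and (c) is equivalent to
\begin{itemize}
\item[(b$'$)] Some neighborhood of $p_0$ contains no definite point.
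\end{itemize}
\end{thm}

The proof of Theorem \ref{B} also gives a global result.

\begin{thm}\label{C}
Let $M$ be a closed $CR$ submanifold of type $(n,k)$ of a Stein manifold, and let $0\leq p\leq n+k$. If $M$ has no definite point, then $H^{p,n}(M)=0$. Otherwise $H^{p,n}(M)$ is infinite dimensional.
\end{thm}

The proofs occupy section 2. Our starting point is the argument of Brinkschulte and Hill \cite{BH}, in which peak forms $e^{\lambda w}a$ violate an a priori estimate; it descends from \cite{H1} and \cite{AFN}. We run that argument backwards. If the estimate fails, we look at a point where a suitably weighted approximate solution is largest, and we find a peak there.

\medskip
What is new is the sufficiency of (b) and (b$'$). The necessity of (b) is due to Cordaro and Hounie \cite{CH1}, and that of (b$'$) follows from the constructions in \cite{AFN}, \cite{BH} and \cite{BHN2}. For $n=1$, condition (b) is condition $(P)$ of Nirenberg and Treves \cite{NT}. For $n>1$, sufficiency was known for tube structures \cite{T} and in corank one \cite{CH2}, where all degrees are now understood \cite{ChT}, \cite{CH3}. Solvability in hyperfunctions was studied in \cite{CTp}. On $CR$ manifolds, local and global vanishing theorems in top degree are known when every Levi form at a nonzero covector is indefinite (\cite{AH}, \cite{AiH}, \cite{N}, \cite{LL}), and for manifolds of finite kind whose Levi forms are trace free for a smooth Hermitian metric \cite{BHN1}. To our knowledge the sufficiency of (b$'$) was open even for smooth hypersurfaces in $\C^3$.

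\section{Proofs of the theorems}

We write both equations as $Du=f$, and denote the transpose of $D$ by $P$. For (\ref{top}) we pair functions by means of the form $d\mu=dZ\wedge dt$, and Stokes' formula gives $P\phi=-(L_1\phi,\dots,L_n\phi)$. In the $CR$ case, $P$ is, up to sign, $\opa_M$ acting on $(n+k-p,0)$-forms.

We begin by recalling the classical obstruction. A {\it peak family} in an open set $V$ is a family $\phi_\lambda=e^{\lambda w}a$ with the following properties: $a$ is smooth with compact support in $V$; $w$ is smooth near that support; $w(x_1)=0$ and $a(x_1)\neq0$ at some point $x_1$; and $P\phi_\lambda=O(\lambda^{-\infty})$ in $\mathcal C^\infty$ as $\lambda\to+\infty$.

\begin{lem}\label{peak}
If (a) holds, then some neighborhood of $p_0$ carries no peak family.
\end{lem}

{\it Proof.} Let $B_r$ denote the coordinate ball of radius $r$ about $p_0$, and let $\mathcal F$ be the Fr\'echet space of smooth $f$ supported in $\ol B_1$. The sets
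$$\{f\in\mathcal F:\ |\la f,\phi\ra|\leq l\,\|P\phi\|_{\mathcal C^l}\ \text{ for all }\phi\in\mathcal C^\infty_c(B_{1/l})\},\qquad l=1,2,\dots,$$
are closed and absolutely convex, and by (a) they cover $\mathcal F$. By Baire's theorem one of them is a neighborhood of $0$. Hence for some $l,l',C$,
$$|\la f,\phi\ra|\leq C\|f\|_{\mathcal C^{l'}}\|P\phi\|_{\mathcal C^l},\qquad f\in\mathcal F,\ \phi\in\mathcal C^\infty_c(B_{1/l}).$$
Given a peak family in $B_{1/l}$, take $f_\lambda(x)=\lambda^{2N}\theta(\lambda^2(x-x_1))$, where $\theta$ is a test section whose integral pairs nontrivially with $a(x_1)$. Then $\la f_\lambda,\phi_\lambda\ra$ has a nonzero limit, while the right hand side tends to $0$. \fin

In the other direction, we shall establish the following property of $P$ on suitable compact sets $K$:
\begin{itemize}
\item[$(R_\kappa)$] If $\phi\in\mathcal E'(K)$ and $P\phi\in W^s$, $s\in\Z$, then $\phi\in W^{s-\kappa}$. If $P\phi=0$, then $\phi=0$.
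\end{itemize}
We use the surjectivity criterion \cite[26.1]{MV}: a continuous linear map between Fr\'echet spaces is onto if and only if, under its transpose, preimages of bounded sets are bounded.

\begin{lem}\label{dual}
Assume $(R_\kappa)$. Then
\begin{equation}\label{est}
\|\phi\|_{s-\kappa}\leq C_s\|P\phi\|_s\qquad\text{for }\phi\in\mathcal E'(K)\text{ with }P\phi\in W^s .
\end{equation}
In the interior of $K$, the equation $Du=f$ has a solution in $W^{s-\kappa}$ if $f$ is of class $W^s$ near $K$, and a smooth solution if $f$ is smooth near $K$.
\end{lem}

{\it Proof.} The closed graph theorem gives (\ref{est}) with an additional term $C\|\phi\|_{s-\kappa-1}$ on the right. Rellich's lemma and the injectivity of $P$ remove this term. The statement on Sobolev solutions follows by the Hahn--Banach theorem.

Now regard $D$ as a map from smooth sections to the Fr\'echet space of smooth sections modulo those flat on $K$. The dual of the latter space is $\mathcal E'(K)$, by \cite[Theorem 2.3.3]{H2}. A bounded subset of $\mathcal E'$ is bounded in some $W^s$, so by (\ref{est}) its preimage in $\mathcal E'(K)$ is bounded. Hence the map is onto. \fin

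We turn to locally integrable structures. The first step is a familiar property of local maximum sets (compare \cite{S}).

\begin{lem}\label{psh}
Suppose that the maximum principle holds in $U_0$ for the solutions $Q(Z)$, where $Q$ is a holomorphic polynomial of degree at most two. Then $\max_{\ol\Omega}v(Z)=\max_{\pa\Omega}v(Z)$ for every nonempty open $\Omega\Subset U_0$ and every smooth plurisubharmonic function $v$ on $\C^m$.
\end{lem}

{\it Proof.} If this fails for $v$, it fails for $v+2\eps|z|^2$ with $\eps>0$ small. Let $q_0\in\Omega$ be a maximum point of $v(Z)+2\eps|Z|^2$ on $\ol\Omega$. Then $z_0=Z(q_0)\notin Z(\pa\Omega)$. By Taylor's formula at $z_0$, there are a polynomial $Q$ of degree at most two with $Q(z_0)=0$, and a radius $0<r<\operatorname{dist}(z_0,Z(\pa\Omega))$, such that
\begin{equation}\label{quad}
\re Q(Z)\leq-\eps|Z-z_0|^2\quad\text{on }\Omega'=\{q\in\Omega:|Z(q)-z_0|<r\}.
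\end{equation}
On $\pa\Omega'$ we have $|Z-z_0|=r$. So $Q(Z)$ violates the maximum principle. \fin

Put $\zeta(x,t)=(Z(x,t),t)\in\C^N$. The next lemma is the central point. It says that the maximum principle extends from solutions to approximate solutions, with an error which is only polynomial in the scale $h$.

\begin{lem}\label{key}
Under the hypothesis of Lemma \ref{psh}, let $U\Subset U_0$ be a ball. Let $F(z,t)$ be an entire function on $\C^m\times\C^n$, let $0<h\leq1$, and suppose that $|\pa_tF|\leq\eta$ at all points within distance $3h$ of $\zeta(\ol U)$. Then
$$\max_{\ol U}|F\circ\zeta|\leq C\Big(\max_{\pa U}|F\circ\zeta|+h^{-n-1}\eta\Big),$$
with $C$ independent of $F$, $h$ and $\eta$.
\end{lem}

{\it Proof.} Let $S$ be the maximum of $|F\circ\zeta|\,e^{|Z|^2}$ on $\ol U$, attained at $q_0$, and write $\zeta(q_0)=(z_0,t_0)$. We may assume $q_0\in U$. Let $\Omega$ be the connected component of $\{q\in U:|Z(q)-z_0|<h\}$ containing $q_0$, and put $g(z)=F(z,t_0)$. We claim that
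\begin{equation}\label{freeze}
|F(\zeta(q))-g(Z(q))|\leq Ch^{1-n}\eta,\qquad q\in\ol\Omega .
\end{equation}
Indeed, the projection of $\ol\Omega$ to $t$-space is connected. Take a grid of closed cubes of diameter $h$ in $\R^n$. At most $Ch^{-n}$ of them meet this projection, and their union is connected. So $t_0$ can be joined to $t(q)$ inside this union by a polygon of length at most $Ch^{1-n}$. For each $t$ on the polygon there is $q'\in\ol\Omega$ with $|t-t(q')|\leq h$, and we have $|Z(q)-Z(q')|\leq2h$. Thus $(Z(q),t)$ lies within $3h$ of $\zeta(q')$. Integrating $\pa_tF(Z(q),\cdot)$ along the polygon gives (\ref{freeze}).

Since $|z|^2-|z-z_0|^2$ is pluriharmonic, $|g(z)|e^{|z|^2-|z-z_0|^2}$ is the modulus of an entire function. Its value at $z_0$ is $S$. Applying Lemma \ref{psh} to its square, we find $q_1\in\pa\Omega$ such that, with $z_1=Z(q_1)$,
$$S\leq|g(z_1)|e^{|z_1|^2-|z_1-z_0|^2}\leq|F(\zeta(q_1))|\,e^{|z_1|^2}e^{-|z_1-z_0|^2}+Ch^{1-n}\eta .$$
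If $q_1\in\pa U$, we are done. Otherwise $|z_1-z_0|=h$, so that $S\leq e^{-h^2}S+Ch^{1-n}\eta$. This gives $S\leq C'h^{-n-1}\eta$. \fin

{\it Proof of Theorem \ref{A}.}

Clearly (c) implies (a). Suppose that a solution $w$ violates the maximum principle on $\Omega$. After subtracting a constant, we have $w(x_1)=0$ at some $x_1\in\Omega$ and $\re w<-c<0$ on $\pa\Omega$. Take $a\in\mathcal C^\infty_c(\Omega)$ equal to $1$ near $\ol\Omega\cap\{\re w\geq-c\}$. Then $e^{\lambda w}a$ is a peak family. By Lemma \ref{peak}, (a) implies (b).

\medskip
Now assume (b). After rescaling $t$ and cutting off the nonlinear part of $\Phi$ outside a small ball, we may suppose that $\Phi$ is defined on $\R^N$, that $|d\Phi|\leq1/4$, and that all higher derivatives are bounded. Choose concentric balls $K\Subset U\Subset U_0$ about $0$, with $K$ closed, such that in $U_0$ the structure is unchanged and the maximum principle holds. By Lemma \ref{dual} it is enough to prove $(R_{2N+3})$ on $K$.

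Let $X_1,\dots,X_N$ be the vector fields dual to $d\zeta_1,\dots,d\zeta_N$; the last $n$ of them are the $L_j$. They commute, and they are skew with respect to $d\mu$. We use the Gaussian kernel of Baouendi and Treves \cite{BT}, in all $N$ variables. For $\phi\in\mathcal E'(\R^N)$ and $\omega\in\C^N$ put
$$G_h\phi(\omega)=\int E_h(\omega-\zeta(q'))\,\phi(q')\,d\mu(q'),\qquad E_h(\omega)=(\pi h^2)^{-N/2}e^{-\sum\omega_i^2/h^2}.$$
This is an entire function, and $\pa_{\omega_i}G_h\phi=G_hX_i\phi$. If $|\omega-\zeta(q)|\leq3h$, then $\re\sum(\omega_i-\zeta_i(q'))^2\geq\frac12|q-q'|^2-Ch^2$, because $|d\Phi|\le1/4$. Therefore, for $0<h\le1$,
\begin{equation}\label{gauss}
|\pa_{q'}^\alpha E_h(\omega-\zeta(q'))|\leq C_\alpha h^{-N-|\alpha|}e^{-|q-q'|^2/4h^2}.
\end{equation}
For a test function $\theta$, the substitution $q'=q+hy$ shows that $(G_h\theta)\circ\zeta\to\theta$ uniformly as $h\to0$. Since this operator commutes with the $X_i$, the convergence holds in $\mathcal C^\infty$.

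Let $\phi\in\mathcal E'(K)$ and $L_j\phi\in W^{-s}$ for all $j$, where $s\geq0$. By (\ref{gauss}), $\pa_{t_j}G_h\phi=G_hL_j\phi$ is $O(h^{-s-N/2})$ within distance $3h$ of $\zeta(\ol U)$. Also by (\ref{gauss}), $(G_h\phi)\circ\zeta$ is bounded on $\pa U$ uniformly in $h$, whatever the order of $\phi$ may be. So Lemma \ref{key} yields
\begin{equation}\label{growth}
\max_{\ol U}|(G_h\phi)\circ\zeta|\leq C_\phi h^{-\sigma},\qquad\sigma=s+\tfrac N2+n+1 .
\end{equation}
For $\theta\in\mathcal C^\infty_c(U)$ consider
$$b(\tau)=\int\big((G_{\sqrt\tau}\phi)\circ\zeta\big)\,\theta\,d\mu=\int\phi\,\big((G_{\sqrt\tau}\theta)\circ\zeta\big)\,d\mu ,$$
so that $b(0+)=\int\phi\,\theta\,d\mu$. We have $\pa_\tau E_{\sqrt\tau}=\frac14\sum\pa_{\omega_i}^2E_{\sqrt\tau}$. Hence, after integration by parts, differentiating $b$ amounts to replacing $\theta$ by $\frac14\sum X_i^2\theta$. By (\ref{growth}),
$$|b^{(j)}(\tau)|\leq C_{\phi,j}\,\tau^{-\sigma/2}\|\theta\|_{2j},\qquad 0<\tau\le1 .$$
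Let $l$ be the least integer greater than $\sigma/2$. Taylor's formula gives
$$|b(0+)|\leq\sum_{j<l}|b^{(j)}(1)|+\int_0^1\tau^{l-1}|b^{(l)}(\tau)|\,d\tau\leq C_\phi\|\theta\|_{2l}.$$
Since $2l\leq\sigma+2\leq s+2N+3$, we conclude that $\phi\in W^{-s-2N-3}$.

If $P\phi\in W^s$ with $s>0$, we apply the case just treated to $X^\alpha\phi$, $|\alpha|\leq s$, and get $\phi\in W^{s-2N-3}$. Finally, if $P\phi=0$, then $G_h\phi(z,t)$ is independent of $t$. It tends to $0$ as $t\to\infty$ in $\R^n$, so it vanishes. Thus $b=0$ for every $\theta$, and $\phi=0$. \fin

On an abstract $CR$ manifold there are no first integrals at our disposal. We replace Lemma \ref{key} by a pointwise inequality for functions with values in a Hilbert space. The computation behind it is the one used in \cite{HN2} for the modulus of a $CR$ function. Here, however, the vector field is chosen only after the maximum point is known, so no regularity of the null directions of the Levi form is needed.

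Call a smooth real function $\psi$ {\it strictly plurisubharmonic} if there is a smooth real $1$-form $\beta$ such that $d\psi+i\beta$ annihilates $T^{0,1}M$ and
\begin{equation}\label{ddc}
i\,d\beta(L,\ol L)=2\re\ol LL\psi+\beta(T_L)
\end{equation}
is positive for all nonvanishing sections $L$ of $T^{0,1}M$. The equality in (\ref{ddc}) follows from $\beta(L)=iL\psi$. There are two examples to keep in mind. In any coordinates, $|x|^2$ is strictly plurisubharmonic near $0$, since one can take $\beta(0)=0$. If $Z:M\to\C^\nu$ is a $CR$ immersion, then $|Z|^2$ is strictly plurisubharmonic: for $\beta=2\im\sum\ol Z_jdZ_j$, the expression (\ref{ddc}) equals $2|\ol LZ|^2$.

\begin{lem}\label{point}
Let $K_0$ be a compact set without definite points. Suppose that a frame $L_1,\dots,L_n$ of $T^{0,1}M$ and a strictly plurisubharmonic function $\psi$ are given near $K_0$. Then there is a constant $C$ with the following property.

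Let $F$ be a $\mathcal C^2$ function with values in a Hilbert space, such that $e^{\tau\psi}\|F\|$ has a local maximum at $x\in K_0$, where $\tau>0$ and $\|F(x)\|=1$. Let $B\ge1$, and suppose that for all $L=\sum c_jL_j$ with constant $c$, $|c|=1$, we have at $x$
\begin{equation}\label{hyp}
|\la LF,F\ra|\leq B,\qquad|\la\ol LLF,F\ra-\la LF,F\ra\la\ol LF,F\ra|\leq B(1+\|R\|),
\end{equation}
where $R=\ol LF-\la\ol LF,F\ra F$. Then $\tau\leq CB^2$.
\end{lem}

{\it Proof.} Put $e=\|F\|^2$. At $x$, let $a=\la LF,F\ra$, $b=\la\ol LF,F\ra$, and let $\gamma$ be the real covector $\im\la dF,F\ra$. Then $Le=a+\ol b$. Since $L\ol L=\ol LL+iT_L$,
$$\re\ol LLe=2\re\la\ol LLF,F\ra+\|LF\|^2+\|\ol LF\|^2-\gamma(T_L).$$
We subtract $|Le|^2$, and use $\|LF\|\geq|a|$ and $\|\ol LF\|^2=|b|^2+\|R\|^2$. This gives
\begin{equation}\label{boch}
\re\ol LL\log e\geq2\re\big(\la\ol LLF,F\ra-ab\big)+\|R\|^2-\gamma(T_L)\geq-3B^2-\gamma(T_L).
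\end{equation}
At the maximum, $de=-2\tau\,d\psi$. Hence $a=\frac12Le+i\gamma(L)=i(\gamma+\tau\beta)(L)$ for every $L$. By (\ref{hyp}) we can therefore write $\gamma+\tau\beta=\xi+\xi'$ with $\xi\in H^o_xM$ and $|\xi'|\leq CB$.

We have no bound for $\xi$. But $x$ is not a definite point, so we can choose the unit vector $c$ such that $\xi(T_L)=0$. For this $L$, the maximum property, (\ref{ddc}) and (\ref{boch}) give
$$0\geq\re\ol LL(\log e+2\tau\psi)\geq\tau\,i\,d\beta(L,\ol L)-CB^2 .$$
As $i\,d\beta(L,\ol L)$ has a positive lower bound on $K_0$, the lemma follows. \fin

To verify (\ref{hyp}) we note that if $LF=AF+G$, where $A$ is a linear operator depending on the point, then at $x$
\begin{equation}\label{canc}
\begin{split}
\la\ol LLF,F\ra&-\la LF,F\ra\la\ol LF,F\ra\\
&=\la AR,F\ra+\la(\ol LA)F+\ol LG,F\ra-\la\ol LF,F\ra\la G,F\ra .
\end{split}
\end{equation}

By a {\it partial connection} on a vector bundle $E$ we mean an operator from sections of $E$ to sections of $(T^{0,1}M)^*\otimes E$ which in local frames has the form $\phi\mapsto(L_j\phi-C_j\phi)_j$, with smooth matrices $C_j$. The operator $\opa_M$ on $(n+k-p,0)$-forms is one.

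\begin{prop}\label{reg}
Suppose that a neighborhood of the compact set $K\subset M$ contains no definite point and carries a strictly plurisubharmonic function $\psi$. Then every partial connection $P$ satisfies $(R_{N+2})$ on $K$.
\end{prop}

{\it Proof.} The main part is a maximum principle for the local order of a distribution. It is reminiscent of the superharmonicity of the regularity function in \cite{DH}.

\medskip
{\it Step 1: the order of a distribution.} Let $\Delta_j$, $j\geq0$, be the usual Littlewood--Paley operators on $\R^N$. Let $\Lambda^{-\sigma}$ be the H\"older--Zygmund space, defined by $\sup|\Delta_jv|=O(2^{j\sigma})$. The order $\sigma_v(x)$ is the infimum of the $\sigma>0$ such that $v$ agrees near $x$ with an element of $\Lambda^{-\sigma}$.

We use the following standard facts (see \cite{Tr}). The order is upper semicontinuous and independent of coordinates and frames. For $v\in\mathcal E'$, it is also the infimum of the $\sigma>0$ such that $\Delta_jv=O(2^{j\sigma})$ on some neighborhood of $x$. Moreover $W^{-s}\subset\Lambda^{-s-N/2}$ and $\Lambda^{-\sigma}\cap\mathcal E'\subset W^{-\sigma-1}$.

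Let $H=|y|^2-\sum\pa_{y_i}^2$, and let $\mathcal H^r$ be the Hilbert space of tempered distributions with norm $\|u\|_{(r)}=\|H^{r/2}u\|_{L^2}$. For $h\in\{1,\frac12,\frac14,\dots\}$ put $v_{x,h}(y)=v(x+hy)$. Given $\Sigma>0$, the following three statements hold for every sufficiently large integer $r$.
\begin{itemize}
\item[(i)] $|\Delta_j(v_{x,h})(y)|\leq C\|v_{x+hy,\,2^{-j}h}\|_{(-r)}$.
\item[(ii)] $\|u\|_{(2-r)}\leq C\sup_{j,y}2^{-j\Sigma}(1+|y|)^{-1}|\Delta_ju(y)|$.
\item[(iii)] If $v\in\mathcal E'\cap\Lambda^{-\Sigma}$ and $\sigma>\sigma_v(x_1)$, then $\|v_{x,h}\|_{(-r)}\leq Ch^{-\sigma}$ for $x$ near $x_1$. For $x$ at distance at least $1$ from $\operatorname{supp}v$, this norm is uniformly bounded.
\end{itemize}
In (i), the left side is obtained by testing $v_{x+hy,2^{-j}h}$ against one of two fixed Schwartz functions. For (ii), write $\la u,\theta\ra=\sum\la\Delta_ju,\tilde\Delta_j\theta\ra$ with slightly wider dyadic cutoffs $\tilde\Delta_j$. The sum $\sum_j2^{j\Sigma}\int(1+|y|)|\tilde\Delta_j\theta|\,dy$ is a continuous seminorm on the Schwartz space, hence at most $C\|\theta\|_{(r-2)}$ for large $r$. In (iii) we may assume $\sigma\leq\Sigma$. Split $v$ into an element of $\Lambda^{-\sigma}\cap\mathcal E'$, which is estimated by (ii), and a distribution vanishing near $x_1$. The second part has order bounded in terms of $\Sigma$. Its contribution is bounded, as is that of $v$ far from its support, because $\|\theta\|_{(r)}$ controls any prescribed rate of decay of finitely many derivatives of $\theta$.

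\medskip
{\it Step 2: localization.} Let $\phi\in\mathcal E'(K)$ and $P\phi\in W^{-s}$, with $s\geq0$. Put $\sigma_1=s+N/2$. We claim that $\sigma_\phi\leq\sigma_1+1$ everywhere. This implies $\phi\in W^{-s-N-2}$.

Suppose the claim is false. For small $\eps>0$, the function $\sigma_\phi+\eps\psi$ attains its maximum over $K$ at a point where $\sigma_\phi$ has a value $\sigma_0>\sigma_1+1$. Take coordinates centered at this point, and normalize $\psi(0)=0$. Fix $0<\eta\leq1/4$ with $\sigma_1+1+\eta<\sigma_0$, and put $\psi_1=\eps(\psi-|x|^4)$. On a small ball $B_{4\rho}$ there are no definite points, $\psi_1$ is strictly plurisubharmonic, $|\psi_1|\leq\eta$, and
$$\sigma_\phi+\psi_1\leq\sigma_0-\eps|x|^4 .$$
Let $v=\chi\phi$, where $\chi\in\mathcal C^\infty_c(B_{3\rho})$ equals $1$ on $B_{2\rho}$. We cut off $\psi_1$ and the coefficients of $L_j$ and $C_j$ outside $B_{3\rho}$, so that they belong to $\mathcal C^\infty_c(\R^N)$ and still $|\psi_1|\le\eta$. The distributions $g_j=L_jv-C_jv$ have order at most $\sigma_1$ on $B_{2\rho}$. Choose $\sigma'$ with
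$$\max(\sigma_0-1,\ \sigma_0-\eps\rho^4,\ \sigma_1+1+\eta)<\sigma'<\sigma_0 .$$
Then
\begin{equation}\label{orders}
\sigma_v+\psi_1<\sigma'+1\ \text{ on }\R^N,\qquad\sigma_v+\psi_1<\sigma'\ \text{ outside }B_\rho .
\end{equation}
Fix $\Sigma\geq\sigma_0+2$ so large that $v$, the $g_j$, and their derivatives of order at most two lie in $\Lambda^{-\Sigma}$. Fix $r$ as in Step 1, large enough that $v_{x,h}$ and $(g_j)_{x,h}$ are $\mathcal C^2$ functions of $x$ with values in $\mathcal H^{2-r}$.

\medskip
{\it Step 3: an extremal point and scale.} For $0<\delta<1$ define
$$w_\delta(x,h)=h^{\sigma'-\psi_1(x)}\min(1,h/\delta),\qquad S_\delta(x,h)=w_\delta(x,h)\,\|v_{x,h}\|_{(-r)} .$$
From now on all constants are independent of $\delta$. By (iii) and (\ref{orders}), $S_\delta$ is uniformly bounded for $x\notin B_\rho$. It is also uniformly bounded when $h$ stays away from $0$. For fixed $\delta$ it tends to $0$ with $h$, uniformly on $\ol B_\rho$. On the other hand $\sup S_\delta\to\infty$ as $\delta\to0$, since otherwise (i) would give $\sigma_0=\sigma_v(0)\leq\sigma'$.

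Consequently, for small $\delta$, $S_\delta$ attains its maximum at some $(x_\delta,h_\delta)$ with $x_\delta\in B_\rho$, and $h_\delta\to0$. Since the maximum exceeds $1$, the number $m_\delta=\|v_{x_\delta,h_\delta}\|_{(-r)}$ satisfies
\begin{equation}\label{large}
m_\delta\geq h_\delta^{-\sigma'+\eta}.
\end{equation}

We have $h^{-|\psi_1(x+hy)-\psi_1(x)|}\leq C(1+|y|)$. Indeed, the left side is bounded for $|y|\leq h^{-1/2}$, and it never exceeds $h^{-2\eta}\leq h^{-1/2}$. It follows that
$$w_\delta(x,h)\leq C\,2^{j\Sigma}(1+|y|)\,w_\delta(x+hy,2^{-j}h).$$
By (i) and maximality, $|\Delta_j(v_{x_\delta,h_\delta})(y)|\leq C2^{j\Sigma}(1+|y|)\,m_\delta$. Now (ii) shows that at the extremal point a stronger norm is controlled as well:
\begin{equation}\label{gain}
\|v_{x_\delta,h_\delta}\|_{(2-r)}\leq C\,m_\delta .
\end{equation}

\medskip
{\it Step 4: the contradiction.} Put $h=h_\delta$, $\tau=\log(1/h)$, and $F(x)=v_{x,h}/m_\delta\in\mathcal H^{-r}$. Then $e^{\tau\psi_1}\|F\|_{(-r)}$ has a maximum at $x_\delta$, where $\|F\|_{(-r)}=1$. Let $L=\sum c_jL_j=\sum a_i\pa_i$ with $|c|=1$. Differentiating in $x$, we find $LF=AF+G$, where
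$$A=\sum_i\frac{a_i(x)-a_i(x+hy)}{h}\,\frac{\pa}{\pa y_i}+\sum_jc_jC_j(x+hy),\qquad G=\frac1{m_\delta}\sum_jc_j(g_j)_{x,h}.$$
The operators $A$ and $\ol LA$ are combinations of $1$ and the $y_l\,\pa/\pa y_i$, with coefficients whose $y$-derivatives of every order are bounded uniformly in $x$ and $h$. So they are uniformly bounded from $\mathcal H^{l}$ to $\mathcal H^{l-2}$ for each integer $l$. With inner products taken in $\mathcal H^{-r}$, (\ref{gain}) gives at $x_\delta$
$$|\la AF,F\ra|+|\la(\ol LA)F,F\ra|\leq C,\qquad|\la AR,F\ra|\leq\|AR\|_{(-r-2)}\|F\|_{(2-r)}\leq C\|R\|_{(-r)} .$$
Since $\pa_xF=h^{-1}\pa_yF$, it also gives $|\la\ol LF,F\ra|\leq C/h$. Finally (iii), (\ref{large}) and $\sigma'-\eta>\sigma_1+1$ yield
$$\|G\|_{(-r)}\leq Ch,\qquad\|\ol LG\|_{(-r)}\leq C .$$
By (\ref{canc}), the hypothesis (\ref{hyp}) holds with $B$ independent of $\delta$. Lemma \ref{point}, applied to $\ol B_\rho$ and $\psi_1$, shows that $\log(1/h_\delta)$ is bounded. This contradicts $h_\delta\to0$ and proves the claim of Step 2.

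\medskip
{\it Step 5: positive $s$, and injectivity.} Let $P\phi\in W^s$ with $s>0$. Fix connections $\nabla$ on $E$ and $TM$, and put $J\phi=(\phi,\nabla\phi,\dots,\nabla^s\phi)$. For a section $L$ of $T^{0,1}M$, commuting derivatives expresses $\nabla_LJ\phi$ as a linear expression in $J\phi$ plus derivatives of $P\phi$ of order at most $s$. Thus $P'J\phi\in W^0$ for some partial connection $P'$. By the case already proved, $J\phi\in W^{-N-2}$, that is, $\phi\in W^{s-N-2}$.

If $P\phi=0$, it follows that $\phi$ is smooth. Suppose that $\phi\neq0$, and fix a Hermitian metric on $E$. Cover $K$ by finitely many compact subsets, near each of which $T^{0,1}M$ has a frame and $E$ has a unitary frame. For each $\tau>0$, the function $e^{\tau\psi}|\phi|$ has a positive maximum at some $x\in K$. For $F=\phi/|\phi(x)|$, formula (\ref{canc}) with $A=\sum c_jC_j$ and $G=0$ gives (\ref{hyp}), with $B$ independent of $\tau$. For large $\tau$ this contradicts Lemma \ref{point}. \fin

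{\it Proof of Theorem \ref{B}.}

If (b$'$) holds, we apply Proposition \ref{reg} to a small closed ball about $p_0$, with $\psi=|x|^2$. Lemma \ref{dual} gives (c), and (c) implies (a).

By Lemma \ref{peak}, it remains to find a peak family in any neighborhood of a definite point $x_1$. We do this as in \cite{BH}. The formal Cauchy--Kowalewski theorem provides functions $\varphi_1,\dots,\varphi_{n+k}$ with independent differentials such that the $\opa_M\varphi_j$ are flat at $x_1$. The image of $\varphi$ is a generic submanifold of $\C^{n+k}$ which has a definite Levi form at $\varphi(x_1)$. It therefore lies locally in a strictly pseudoconvex hypersurface. Composing the Levi polynomial of that hypersurface with $\varphi$, we get a function $w$ such that $w(x_1)=0$, $\re w\leq-c|x-x_1|^2$, and $\opa_Mw$ is flat at $x_1$.

Let $a$ be an $(n+k-p,0)$-form with small support which agrees to infinite order at $x_1$ with $d\varphi_1\wedge\dots\wedge d\varphi_{n+k-p}$. Then $\opa_Ma$ is flat at $x_1$. Since $|x-x_1|^{2l}e^{-c\lambda|x-x_1|^2}=O(\lambda^{-l})$ for every $l$, the forms $e^{\lambda w}a$ are a peak family. \fin

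{\it Proof of Theorem \ref{C}.}

Embedding the Stein manifold, we obtain a proper $CR$ embedding $Z:M\to\C^\nu$. Suppose that $M$ has no definite point. By Proposition \ref{reg} with $\psi=|Z|^2$, the estimate (\ref{est}) holds on each of the compact sets $K_R=\{|Z|\leq R\}$.

Let $\phi\in\mathcal E'(M)$ with $\operatorname{supp}P\phi\subset K_R$. We claim that $\operatorname{supp}\phi\subset K_R$. Let $w=\la Z,e\ra-R-\eps$, where $e$ is a unit vector and $\eps>0$. Then $P(e^{\lambda w}\phi)=e^{\lambda w}P\phi$ tends to $0$ in some Sobolev norm as $\lambda\to+\infty$. By (\ref{est}), so does $e^{\lambda w}\phi$. If the test form $\theta$ is supported in $\{\re w>0\}$, then
$$\la\phi,\theta\ra=\la e^{\lambda w}\phi,e^{-\lambda w}\theta\ra\to0 .$$
This proves the claim. Together with (\ref{est}), it shows that preimages of bounded sets under $P$ are bounded in $\mathcal E'(M)$. By the surjectivity criterion, $H^{p,n}(M)=0$.

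If definite points exist, they form an open set. Choose infinitely many of them, say $x_i$, with pairwise disjoint neighborhoods $V_i$. By Theorem \ref{B} there are smooth $(p,n)$-forms $f_i$, supported in $V_i$, which are not exact in any neighborhood of $x_i$. Their classes are linearly independent. \fin

\section{Corollaries and remarks}

The proof of (b)$\Rightarrow$(c) used only the conclusion of Lemma \ref{psh}. So if (\ref{top}) is not solvable at $p_0$, then a quadratic peak (\ref{quad}) occurs arbitrarily close to $p_0$.

Recall that a locally integrable structure is {\it hypocomplex} if every germ of a distribution solution is a holomorphic function of $Z$.

\begin{cor}\label{hypo}
In a hypocomplex structure, (\ref{top}) is locally solvable at every point, both in smooth functions and in distributions.
\end{cor}

{\it Proof.} Otherwise we have (\ref{quad}) near some point $q_0$. Then $\exp(-(-Q(Z))^{-1/2})$, extended by $0$ where $Z=z_0$, is a smooth solution. It is flat at $q_0$ but does not vanish identically near $q_0$. So it is not a holomorphic function of $Z$. \fin

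Next let $M$ be a closed real hypersurface which divides a Stein manifold $X$ of dimension $n+1$ into two manifolds with boundary $X^+$ and $X^-$. Denote by $H^{p,n}(X^\pm)$ the Dolbeault groups of forms which are smooth up to $M$.

\begin{cor}
If the Levi form of $M$ is nowhere definite, then $H^{p,n}(X^+)=H^{p,n}(X^-)=0$ for $0\leq p\leq n+1$.
\end{cor}

{\it Proof.} In the exact Mayer--Vietoris sequence of \cite{AH},
$$H^{p,n}(X)\to H^{p,n}(X^+)\oplus H^{p,n}(X^-)\to H^{p,n}(M),$$
the first group vanishes because $X$ is Stein, and the last one by Theorem \ref{C}. \fin

Proposition \ref{reg} makes no use of the involutivity of $T^{0,1}M$. Thus let $L_1,\dots,L_n$ be any smooth complex vector fields which, together with their conjugates, are linearly independent, and whose Levi forms are nowhere definite. Then $\sum(L_j+c_j)u_j=f$ is locally solvable in $\mathcal C^\infty$ for arbitrary smooth $c_j$.

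\medskip
Some global hypothesis is needed in Theorem \ref{C}. The product of a circle with an elliptic curve is Levi flat, yet its group $H^{0,1}$ is infinite dimensional.

\medskip
We have not tried to minimize the loss of derivatives in (c). The examples of Journ\'e and Tr\'epreau \cite{JT} indicate that in Theorem \ref{A} it cannot be removed altogether. We also make no claim about degrees below $n$: our method depends on the fact that $P$ acts on forms of degree $(\cdot,0)$, to which maximum principles apply.

\section{Examples}

For a real hypersurface in $\C^3$, Theorem \ref{B} says that the Poincar\'e lemma holds in degree $2$ at $p_0$ exactly when the determinant of the Levi form is nonpositive near $p_0$. The zero set of the determinant may be arbitrary. A simple instance is $\im w=|z_1|^2-|z_2|^4$. Its Levi form at the origin is semidefinite and nonzero, hence neither indefinite nor trace free for any metric.

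\medskip
More generally, let $f:\C^n\to\C^a$ and $g:\C^n\to\C^b$ be holomorphic, with $a,b<n$, and let
$$M=\{(z,w)\in\C^n\times\C:\ \im w=|f(z)|^2-|g(z)|^2\}.$$
The form $|df|^2-|dg|^2$ is nonpositive on $\ker df\neq0$ and nonnegative on $\ker dg\neq0$. So $M$ has no definite point, and $H^{p,n}(M)=0$ by Theorem \ref{C}, however the rank and the signature of the Levi form may jump.

\medskip
The $(0,1)$ tangent vector of a complex curve contained in an abstract $CR$ manifold is null for every Levi form. Since the definite points form an open set, Theorem \ref{B} applies as soon as a dense set of points of $M$ lie on germs of complex curves. These curves need not form a foliation, and $M$ need not be embeddable.

\medskip
Finally, here are structures of arbitrary corank which in general are neither $CR$ nor tubes. Let $m=n$, and suppose that $t\mapsto\Phi(x,t)$ is injective for each $x$; it may be flat on a large set. By invariance of domain, $Z$ is an open map into $\C^m$. Then (\ref{quad}) is impossible, since $\re Q$ is harmonic. Hence (\ref{top}) is locally solvable in $\mathcal C^\infty$.

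\end{document}
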